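# Slow decay for semilinear damped waves on flat tori without geometric control

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the defocusing semilinear wave equation on a two-dimensional flat torus or rectangle, damped on an arbitrary open set. The linear decay rate is then in general not integrable in time, whereas the known nonlinear results require integrability. We bound the infinite-horizon quadratic cost of a solution from above by its energy and from below by a weaker norm. For analytic nonlinearities of polynomial growth without a quadratic term, such as the cubic one, we deduce that the energy of every finite-energy solution tends to zero. Smooth solutions stay bounded in $H^2\times H^1$ and obey exactly the same polynomial decay estimates as the linear equation. Analyticity is not needed if the damping region contains a strip.

**Key words:** Semilinear wave equation, localized damping, infinite-horizon cost, slow decay rate, unique continuation.

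**AMS subject classifications:** 35B40, 35L71, 35B60, 93D20.

## 1 Introduction

Our purpose is to describe the large time behaviour of the equation
$$u_{tt}-\Delta u+\alpha u+b(x)u_t+f(u)=0$$
on flat two-dimensional tori and rectangles, when some rays never meet the damping region. We ask whether the energy of large solutions tends to zero, and at which rate.

Under the geometric control condition (GCC) of [4], the linear equation decays exponentially. The semilinear equation was treated under such conditions in [12, 20, 8]. Joly and Laurent [15] obtained stabilization under the GCC alone for analytic $f$, and Laurent and Loyola [17] have since proved unique continuation in finite time under the GCC.

Without the GCC, the linear equation decays at a rate $h(t)$ only for smoother data. On a flat torus, Anantharaman and Léautaud [1] proved that $h(t)=O(t^{-1/2})$ for any open damping region; see [9] for a recent refinement. They also showed that $h(t)\ge c/t$ as soon as a geodesic avoids the support of $b$.

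The closest earlier work on the nonlinear problem is that of Joly and Laurent [16]. They prove stabilization without the GCC when $h$ is integrable, and they stress that their method depends on this. They also need either a pseudo-convex foliation, or an analytic $f$ of degree $p$ together with $h(t)=O(t^{-\beta})$ for some $\beta>2p$. A torus with an undamped strip is therefore never covered. To our knowledge this case has remained open, even for $f(u)=u^3$ and a square damped on a strip.

Our approach resembles that of Han and Zuazua [11]. For linear hyperbolic systems with weak observability, they use the infinite-horizon quadratic cost as a Lyapunov function, although its upper and lower bounds involve different norms. They also estimate solutions by testing them against damped waves. Both steps have analogues below. The first question is the following.

**Q1.** Is the infinite-horizon cost of a large semilinear wave finite when the damping region is an arbitrary open set?

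We show that the cost is bounded by the energy and that it controls the $L^2\times H^{-1}$ norm of the state. This requires a new unique continuation theorem. As in [10, 15], we prove that a solution which is not damped at all is analytic in time. Those works rely on fast linear decay. We replace it by Carleman estimates whose weight depends on the direction of propagation.

A finite cost yields only weak convergence, because the nonlinearity might move energy to high frequencies faster than the damping removes it. This leads to the second question.

**Q2.** Does the energy tend to zero, and does the linear decay rate persist?

We show that the cost bounds the distance between the solution and a linear damped wave, uniformly in time. The main tool is an $L^4$ estimate, without loss, for waves of frequency $N$ on time intervals of length up to $N$.

Section 2 contains the setting, two preliminary estimates and the main results. The proofs are in Section 3. Section 4 gives examples, and Section 5 lists conclusions and remaining problems.

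## 2 Preliminary and main results

### 2.1 Problem formulation

Let $\mathbb T=\mathbb R^2/(\ell_1\mathbb Z\times\ell_2\mathbb Z)$, $\Box=\partial_t^2-\Delta$ and $\alpha>0$. We write $\|\cdot\|_q$ for the norm of $L^q(\mathbb T)$ and $z=(u,u_t)$. Consider real solutions of
$$\Box u+\alpha u+b(x)u_t+f(u)=0,\qquad z(0)=z_0. \tag{2.1}$$

**(H1).** $b\in L^\infty(\mathbb T)$, $b\ge0$, and $b\ge b_0>0$ a.e. on a nonempty open set $\omega$.

**(H2).** $f\in C^2(\mathbb R)$, $rf(r)\ge0$, and $|f''(r)|\le C(1+|r|)^{p-2}$ for some $p\ge3$. In addition, either (a) $f$ is real analytic, or (b) $\omega$ contains a closed geodesic.

**(H3).** $|f''(r)|\le C|r|$ for $|r|\le1$.

Set $m=\alpha+f'(0)>0$ and $g(r)=f(r)-f'(0)r$. Let $\mathcal H_1=H^2\times H^1$, and let $\mathcal H=H^1\times L^2$ with
$$\|(w_0,w_1)\|_{\mathcal H}^2=\|\nabla w_0\|_2^2+m\|w_0\|_2^2+\|w_1\|_2^2 .$$
The linearized equation $(\Box+m)w+bw_t=0$ generates a contraction semigroup $S(t)$ on $\mathcal H$, whose generator has domain $\mathcal H_1$. By [7], $S(t)z_0\to0$ for every $z_0\in\mathcal H$.

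The map $u\mapsto f(u)$ is Lipschitz from bounded subsets of $H^1$ into $L^2$. Hence (2.1) is globally well posed in $\mathcal H$, and
$$E(t)=\int_{\mathbb T}\Big(\frac{u_t^2+|\nabla u|^2+\alpha u^2}{2}+\int_0^uf\Big)dx\quad\text{satisfies}\quad E'=-\|\sqrt b\,u_t\|_2^2. \tag{2.2}$$
On bounded sets, $E$ is comparable to $\|z\|_{\mathcal H}^2$. Constants $C$ may depend on the equation. Constants $C_R$ may also depend on a bound $R$ for the data.

For a time interval $J$, put
$$\|w\|_{E(J)}=\sup_J\|(w,w_t)\|_{\mathcal H},\qquad \|w\|_{Q(J)}^2=\int_J\big(\|w\|_2^2+\|\Box w\|_2^2\big)dt,$$
and $\|w\|_{X(J)}=\|w\|_{E(J)}+\|w\|_{Q(J)}$. We omit $J$ when $J=[0,\infty)$, and we write $I_n=[n,n+1]$. Solving the ordinary differential equation of each Fourier mode gives
$$\sup_{I_n}\|(w,w_t)\|_{L^2\times H^{-1}}\le C\|w\|_{Q(I_n)}. \tag{2.3}$$
We shall use the Gagliardo–Nirenberg inequality
$$\|v\|_r^r\le C\|v\|_q^q\|v\|_{H^1}^{r-q},\qquad 2\le q\le r<\infty. \tag{2.4}$$
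The Schrödinger equation on $\mathbb T$ is observable from $\omega$, see [14, 6]. By [18, Theorem 5.1], this gives
$$\|v\|_2\le C\big(\|(\Delta+\lambda)v\|_2+\|v\|_{L^2(\omega)}\big),\qquad v\in H^2,\ \lambda\in\mathbb R. \tag{2.5}$$

**Lemma 2.1.** *Assume (H1). For every interval $J$ of length at least $2$, possibly infinite,*
$$\|w\|_{Q(J)}\le C\big(\|(\Box+m)w\|_{L^2(J\times\mathbb T)}+\|\sqrt b\,w_t\|_{L^2(J\times\mathbb T)}+\|w\|_{E(J)}\big). \tag{2.6}$$

**Proof.** For all real $\tau$,
$$\|v\|_2\le C\|(-\Delta+m-\tau^2)v\|_2+C|\tau|\,\|\sqrt b\,v\|_2 .$$
This follows from the coercivity of $-\Delta+m$ for small $|\tau|$, and from (2.5) otherwise.

Let $J$ be bounded. Apply this inequality to the time Fourier transform of $\zeta(t)w$, where the cutoff $\zeta$ is supported in $J$ and equals $1$ at distance at least $1$ from its endpoints. The terms containing $\zeta'$, $\zeta''$ or $1-\zeta$ are bounded by $C\|w\|_{E(J)}$. This bounds $\|w\|_{L^2(J\times\mathbb T)}$, and hence also $\|\Box w\|_{L^2(J\times\mathbb T)}$. The constant does not depend on $J$, so unbounded intervals follow by a limit. $\square$

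Let $I=\sum_NP_N$, $N=1,2,4,\dots$, be a Littlewood–Paley decomposition in $x$ with nonnegative symbols. The symbol of $P_1$ is supported in $|k|\le2$. For $N\ge2$, $P_N=\varphi(D/N)$ with $\varphi$ supported in $\frac12\le|\xi|\le2$. Define the functions of time
$$h_N(w)=\|P_Nw\|_4+N^{-1}\|P_Nw_t\|_4,\qquad e_N(w)=\|P_N(w,w_t)\|_{H^1\times L^2}.$$
The next proof uses lattice point counting in the manner of [21, 5].

**Lemma 2.2.** *If $1\le L\le N$ and $I$ is an interval of length at most $L$, then*
$$\|h_N(w)\|_{L^4(I)}\le CL^{1/8}N^{-5/8}\Big(\inf_Ie_N(w)+\int_I\|P_N\Box w\|_2\,dt\Big). \tag{2.7}$$

**Proof.** The case $N=1$ is finite-dimensional. For $N\ge2$, apply Duhamel's formula to $P_N(w_t\pm i|D|w)$, starting from any point of $I$. It then suffices to prove
$$\|e^{it|D|}v\|^4_{L^4((0,L)\times\mathbb T)}\le CL^{1/2}N^{3/2}\|v\|_2^4 \tag{2.8}$$
for $v=\sum_{|k|\le2N}v_ke^{ik\cdot x}$.

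The Fourier coefficient of $(e^{it|D|}v)^2$ at $\xi$ is $\sum_kv_kv_{\xi-k}e^{it(|k|+|\xi-k|)}$. Majorize the indicator function of $(0,L)$ by $\phi(t/L)$, where $\phi\ge0$ and $\hat\phi$ has compact support. The Cauchy–Schwarz inequality bounds the left side of (2.8) by $CL\,n_*\|v\|_2^4$. Here $n_*$ is the largest number of points $k$ of the dual lattice in a set
$$\{k:\ 2a_1\le|k|+|\xi-k|<2a_2\},\qquad 0\le a_1\le2N,\quad a_2=a_1+\tfrac1{2L}.$$

The set $\{|k|+|\xi-k|<2a\}$ is convex, with area $\pi a(a^2-|\xi|^2/4)_+^{1/2}$. The two areas therefore differ by at most
$$\pi(a_2-a_1)a_2+\pi a_1(a_2^2-a_1^2)^{1/2}\le CN^{3/2}L^{-1/2}.$$
The number of lattice points in a convex set of diameter $O(N)$ equals its area divided by the covolume, up to $O(N)$. Thus $n_*\le C(N^{3/2}L^{-1/2}+N)\le CN^{3/2}L^{-1/2}$, which gives (2.8). $\square$

Let $u$ solve (2.1), possibly with $b=0$, and suppose $\|u\|_{E(I_n)}\le R$. Then $\|\Box u\|_2\le C_R\|z\|_{\mathcal H}$. By (2.7) with $L=1$ and Bernstein's inequality, $P_Nu$ is bounded by $C_RN^{-1/8}\|u\|_{E(I_n)}$ in $L^4(I_n;L^\infty)$, and by $C\|u\|_{E(I_n)}$ in $L^\infty(I_n\times\mathbb T)$. With $\sigma=1/(8p)$, interpolation gives
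$$N^{2\sigma}\|P_Nu\|_{L^{2p}(I_n;L^\infty)}+\|u\|_{L^{2p}(I_n;C^\sigma)}\le C_R\|u\|_{E(I_n)}. \tag{2.9}$$

The following unique continuation result is proved in Section 3.1.

**Proposition 2.1.** *Assume (H1) and (H2). Let $u\in L^\infty(\mathbb R;H^1)\cap W^{1,\infty}(\mathbb R;L^2)$ solve $\Box u+\alpha u+f(u)=0$. If $u_t=0$ in $\mathbb R\times\omega$, then $u=0$.*

### 2.2 Main results

Define the infinite-horizon cost along the solution of (2.1) by
$$\mathcal J(z_0)=\int_0^\infty\big(\|u\|_2^2+\|\sqrt b\,u_t\|_2^2\big)dt .$$

**Theorem 2.1.** *Assume (H1) and (H2). If $\|z_0\|_{\mathcal H}\le R$, then*
$$C_R^{-1}\|z_0\|^2_{L^2\times H^{-1}}\le\mathcal J(z_0)\le C_R\|z_0\|_{\mathcal H}^2. \tag{2.10}$$
*In particular, $\mathcal J(z(t))$ decreases to $0$, and $z(t)\to0$ weakly in $\mathcal H$.*

**Theorem 2.2.** *Assume (H1), (H2) and (H3).*

*(1) If $\|z_0\|_{\mathcal H}\le R$, then*
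$$\sup_{t\ge0}\|z(t)-S(t)z_0\|_{\mathcal H}\le C_R\,\mathcal J(z_0)^{1/2}. \tag{2.11}$$
*Moreover, $\|z(t)\|_{\mathcal H}\to0$ as $t\to\infty$, for every $z_0\in\mathcal H$.*

*(2) If $\|z_0\|_{\mathcal H_1}\le R$, then for all $t\ge0$*
$$\|z(t)\|_{\mathcal H_1}+(1+t)^{1/2}\|z(t)\|_{\mathcal H}\le C_R\|z_0\|_{\mathcal H_1}. \tag{2.12}$$

*(3) Let $\beta>0$. The linear estimate*
$$\|S(t)z_0\|_{\mathcal H}\le C(1+t)^{-\beta}\|z_0\|_{\mathcal H_1} \tag{2.13}$$
*holds if and only if, for every $R$, the solutions of (2.1) with $\|z_0\|_{\mathcal H_1}\le R$ satisfy*
$$\|z(t)\|_{\mathcal H}\le C_R(1+t)^{-\beta}\|z_0\|_{\mathcal H_1}. \tag{2.14}$$

**Remark 2.1.** In [16], a polynomial rate is transferred to the nonlinear equation for $\beta>1$, and the bound in $\mathcal H_1$ is proved when the decay is faster than every power of $t$. Theorem 2.2 makes no assumption on the linear rate. On the other hand, [16] allows curved surfaces, quadratic terms and $x$-dependent nonlinearities.

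**Remark 2.2.** If $f$ is odd, all these results hold on a rectangle with Dirichlet conditions, for any $\alpha\ge0$. Extend $u$ oddly and $b$ evenly across the sides to obtain (2.1) on a torus. The condition $\alpha>0$ is used only through the coercivity of $-\Delta+\alpha$. For functions odd in each variable, coercivity follows from Poincaré's inequality. Condition (H2)(b) holds if $\omega$ contains a strip parallel to one side and crossing the rectangle.

## 3 Proof of main results

### 3.1 Proof of Proposition 2.1

The first lemma is a Carleman estimate with a convex weight, obtained by the classical commutator method [13]. In the statements and proofs of Lemmas 3.1 and 3.2, $\|\cdot\|$ is the norm of $L^2(\mathbb R\times\mathbb T)$, except where a one-dimensional norm is specified.

**Lemma 3.1.** *Let $\theta$ be the direction of a closed geodesic. Let $a\ge0$ be smooth and nonzero, with $\theta\cdot\nabla a=0$. For each $\varepsilon>0$ there are a constant $C$ and a function $\rho\in C^\infty(\mathbb T)$, with $\rho\ge1$ and $\theta\cdot\nabla\rho=0$, such that*
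$$\|\rho W\|\le\varepsilon\|\rho\,\Box W\|+C\|a^{1/2}W\|\qquad\text{whenever }W,\ \Box W\in L^2(\mathbb R\times\mathbb T). \tag{3.1}$$

**Proof.** By mollification we may assume that $W$ is smooth. Cut $\mathbb T$ along a closed geodesic of direction $\theta$ on which $a>0$. This gives a cylinder with transversal variable $y\in(0,\ell)$, and $a\ge c>0$ on a set $O=(0,d)\cup(\ell-d,\ell)$. Take Fourier transforms in $t$ and along the geodesic. It remains to show, in $L^2(0,\ell)$ and uniformly in $\mu\in\mathbb R$, that
$$\|\rho v\|\le\varepsilon\|\rho F\|+C\|v\|_{L^2(O)},\qquad F=v''+\mu v .$$
Let $\nu=1/\varepsilon$. Choose $\chi_0\in C_c^\infty(0,\ell)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $[d/2,\ell-d/2]$. Set $\rho=\chi_0e^{\nu y^2/2}+1-\chi_0$.

Suppose first that $\mu\ge1$. By variation of constants, $v$ is within $C\mu^{-1/2}\|F\|$ of a solution of the homogeneous equation. Such solutions are observable from $O$, uniformly in $\mu\ge1$. Hence $\|v\|\le C\mu^{-1/2}\|F\|+C\|v\|_{L^2(O)}$. This proves the claim for $\mu\ge\mu_0$, where $\mu_0$ depends on $\rho$ and $\varepsilon$.

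Now let $\mu\le\mu_0$. The conjugated operator $(\partial_y-\nu y)^2+\mu$ has symmetric part $\partial_y^2+\nu^2y^2+\mu$ and antisymmetric part $-2\nu y\partial_y-\nu$. Their commutator is $4\nu(-\partial_y^2+\nu^2y^2)\ge4\nu^2$. Applying this to $e^{\nu y^2/2}\chi_0v$ gives
$$2\nu\|e^{\nu y^2/2}\chi_0v\|\le\|\rho F\|+C\|v'\|_{L^2(\operatorname{supp}\chi_0')}+C\|v\|_{L^2(O)}.$$
Multiply the equation by $\chi_1^2\bar v$, where $\chi_1\in C_c^\infty(O)$ equals $1$ on $\operatorname{supp}\chi_0'$. Since $\mu\le\mu_0$, we get $\|\chi_1v'\|^2\le C\|F\|\|v\|_{L^2(O)}+C\|v\|_{L^2(O)}^2$. By Young's inequality, the right side of the last display is at most $2\|\rho F\|+C\|v\|_{L^2(O)}$. The claim follows. $\square$

Fix a nonzero $\chi\in C_c^\infty(\omega)$ with $\chi\ge0$. The next lemma treats waves travelling in nearly one direction. Averaging the observation along geodesics is familiar from Schrödinger observability, see [6].

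**Lemma 3.2.** *Let $|\theta|=1$ and $K\ge1$. There are $\eta\in(0,\frac12]$, $\kappa_0\ge1$ and $C$ with the following property. Suppose that $\sup_n\|V\|_{L^2(I_n;L^\infty)}\le K$ and $\kappa\ge\kappa_0$. If $w\in W^{1,\infty}(\mathbb R;L^2)$ has its spatial frequencies in the disc $|k-\kappa\theta|\le\eta\kappa$, then*
$$\sup_t\big(\|w\|_2+\kappa^{-1}\|w_t\|_2\big)\le C\mathcal D, \tag{3.2}$$
*where*
$$\mathcal D=\sup_n\|(\Box+V)w\|_{L^2(I_n\times\mathbb T)}+\sup_t\|\chi^{1/2}w\|_2 .$$

**Proof.** *Step 1: choice of the weight.* For $T>0$ put
$$a(x)=\frac1T\int_0^T\chi(x+t\theta)\,dt,\qquad\psi(x)=\int_0^T\Big(1-\frac tT\Big)\chi(x+t\theta)\,dt .$$
Then $a=\chi+\theta\cdot\nabla\psi$. Let $\varepsilon=1/(8K)$. If the geodesics of direction $\theta$ are closed, let $T$ be their length and take $\rho$ from Lemma 3.1. Otherwise they are dense, so $a>0$ everywhere for large $T$, and we take $\rho=1$. In both cases (3.1) holds.

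*Step 2: an estimate integrated in time.* Assume $\mathcal D<\infty$. Fix $t_0\in\mathbb R$ and set $W=\zeta w$, where $\zeta(t)=1/\cosh(\gamma(t-t_0)/\kappa)$ and $\gamma\in(0,1]$ will be chosen later. Put $F=(\Box+V)W$ and
$$e(t)=\kappa^{-2}\int_{\mathbb T}\rho^2\big(|W_t|^2+|\nabla W|^2\big)dx,\qquad\Sigma^2=\sum_{n\in\mathbb Z}\sup_{I_n}e<\infty .$$
The frequency localization gives $\|(\nabla-i\kappa\theta)W(t)\|_2\le\eta\kappa\|W(t)\|_2$. So, for small $\eta$, we have $\|\rho W(t)\|_2^2\le2e(t)$, and consequently
$$\|W\|^2\le2\Sigma^2,\qquad\|W_t\|\le\kappa\Sigma,\qquad\|\rho VW\|^2\le2K^2\Sigma^2 .$$

Let $\mathcal R$ denote any quantity bounded in modulus by $C(\eta+\kappa^{-1})(\Sigma^2+\|\Box W\|^2)$, where $C$ is independent of $\eta$, $\kappa$ and $\gamma$. We have
$$e'=2\kappa^{-2}\operatorname{Re}\int_{\mathbb T}\big(\rho^2\Box W-\nabla\rho^2\cdot\nabla W\big)\overline{W_t}\,dx .$$
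Since $\theta\cdot\nabla\rho=0$, we may replace $\nabla W$ here by $(\nabla-i\kappa\theta)W$. Thus $\int|e'|\,dt=\mathcal R$. Integrating by parts in $\kappa^{-2}\operatorname{Re}\iint\Box W\,\rho^2\overline W$ gives
$$\int e\,dt=2\kappa^{-2}\|\rho\nabla W\|^2+\mathcal R=2\|\rho W\|^2+\mathcal R .$$
Therefore $\Sigma^2\le\int(e+|e'|)\,dt\le2\|\rho W\|^2+\mathcal R$.

Next,
$$\operatorname{Im}\iint\Box W\,\psi\overline W=\operatorname{Im}\iint\overline W\,\nabla W\cdot\nabla\psi=\kappa\iint(\theta\cdot\nabla\psi)|W|^2+O(\eta\kappa\|W\|^2).$$
Hence $\|a^{1/2}W\|^2=\|\chi^{1/2}W\|^2+\mathcal R$. Inserting these estimates in (3.1), we find
$$\Sigma^2\le16\varepsilon^2K^2\Sigma^2+C\|F\|^2+C\|\chi^{1/2}W\|^2+\mathcal R .$$
Here $16\varepsilon^2K^2=\frac14$ and $\|\Box W\|^2\le2\|F\|^2+4K^2\Sigma^2$. For $\eta$ small and $\kappa_0$ large, we obtain
$$\Sigma^2+\|\Box W\|^2\le C\big(\|F\|^2+\|\chi^{1/2}W\|^2\big). \tag{3.3}$$

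*Step 3: the pointwise estimate.* We have $F=\zeta(\Box+V)w+2\zeta'w_t+\zeta''w$. Since $|\zeta'|+|\zeta''|\le2\gamma\zeta/\kappa$, the last two terms have norm at most $C\gamma\Sigma$. Fix $\gamma$ so small that they are absorbed in (3.3). Then $\Sigma^2+\|\Box W\|^2\le C\kappa\mathcal D^2$.

Finally, $W$ decays at infinity, $\zeta(t_0)=1$ and $\zeta'(t_0)=0$. The unweighted energy identity gives
$$\kappa^{-2}\big(\|w_t(t_0)\|_2^2+\|\nabla w(t_0)\|_2^2\big)\le2\kappa^{-2}\|\Box W\|\|W_t\|\le C\mathcal D^2 .$$
Since $t_0$ is arbitrary, (3.2) follows. $\square$

Given $K$, the open discs $|\xi-r\theta|<\eta(\theta)r$, with $\frac12\le r\le2$ and $|\theta|=1$, cover $\operatorname{supp}\varphi$. Take a finite subcover and write $\varphi=\sum_j\pi_j$, with each $\pi_j$ smooth and supported in one disc. Let $P$ denote any of the operators $\pi_j(D/N)$. Then (3.2) applies to $w=Pv$ for all $N\ge N_0$, with $\kappa$ comparable to $N$.

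The operator $P$ is convolution with $k_N(y)=N^2k(Ny)$, where $k$ is a Schwartz function of integral zero. Write $\delta_yv(x)=v(x-y)-v(x)$. If $v$ vanishes near $\operatorname{supp}\chi$, the decay of $k$ gives
$$\|\chi^{1/2}Pv\|_2\le CN^{-2}\|v\|_2. \tag{3.4}$$

Set $s=1+\sigma\in(1,\frac32)$ and define the spaces $Y$ and $Z$ by the norms
$$\|v\|_Y=\sup_{t\in\mathbb R,\,N}N^s\|P_Nv\|_2,\qquad\|v\|_Z=\|v\|_Y+\sup_{t\in\mathbb R,\,N}N^{s-1}\|P_Nv_t\|_2 .$$
Thus $Y=L^\infty(\mathbb R;B^s_{2,\infty})$. It is an algebra of bounded functions, see [3]. Bernstein's inequality gives
$$\|\delta_yv\|_4\le C|y|^{s-1/2}\|v\|_Y,\qquad\|v_t\|_{L^\infty L^2}\le C\|v\|_Z. \tag{3.5}$$
The first bound and the description of $B^s_{2,\infty}$ by second differences show that $\|\phi(v)\|_Y\le C\|\phi\|_{C^2}$. Here $C$ depends on $\|v\|_Y$, and the $C^2$ norm is taken on an interval containing the range of $v$.

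**Proof of Proposition 2.1.** *Step 1: $u\in Z$.* By (2.9), the potential $V=\alpha+f'(u)$ satisfies the hypothesis of Lemma 3.2 for some $K$. Moreover,
$$(\Box+V)Pu=f'(u)Pu-Pf(u)=-\int k_N(y)\big[\delta_y(f(u))-f'(u)\delta_yu\big]dy .$$
By Taylor's formula, the $L^2(\mathbb T)$ norm of this function is at most $C(1+\|u\|_{C^\sigma})^{p-1}\|\nabla u\|_2N^{-s}$. By (2.9), its norm in $L^2(I_n\times\mathbb T)$ is at most $CN^{-s}$.

In $\omega$, $u$ is independent of $t$ and solves $\Delta u=\alpha u+f(u)\in L^2$, so it belongs to $H^2_{\rm loc}(\omega)$. Splitting $u$ with a cutoff and using (3.4) gives $\|\chi^{1/2}Pu\|_2\le CN^{-2}$. Now (3.2) shows that $u\in Z$. In particular, $u$ is bounded.

*Step 2: in case (b), $u_t=0$.* The function $v=u(\cdot+h)-u$ vanishes in $\mathbb R\times\omega$. It satisfies $(\Box+V_h)v=0$ with a bounded potential, say $|V_h|\le K$. Apply Lemma 3.1 with $a$ supported in $\omega$, with $\varepsilon=1/(2K)$, and with $W=\zeta(t/T)v$, where $\zeta\in C_c^\infty(\mathbb R)$ and $\zeta(0)=1$. The potential is absorbed, and we get $\|W\|_{L^2}\le CT^{-1/2}$ for $T\ge1$. Letting $T\to\infty$ gives $v=0$.

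*Step 3: a linear estimate.* Let $V\in Y$. Let $v\in Z$ vanish in $\mathbb R\times\omega$, and suppose that $G=(\Box+V)v\in Y$. We claim that
$$\|v\|_Z\le C\big(\|G\|_Y+\|v\|_{L^\infty L^2}\big), \tag{3.6}$$
where $C$ depends only on a bound for $\|V\|_Y$. Indeed,
$$(\Box+V)Pv=PG-v\,PV-\int k_N(y)\,\delta_yV\,\delta_yv\,dy .$$
By (3.2), (3.4) and (3.5), for $N\ge N_0$,
$$N^s\|P_Nv\|_2+N^{s-1}\|P_Nv_t\|_2\le C\big(\|G\|_Y+\|v\|_{L^\infty(\mathbb R\times\mathbb T)}+N^{1-s}\|v\|_Y\big).$$
Enlarge $N_0$ so that $CN_0^{1-s}\le\frac14$. For $N<N_0$, bound $P_Nv_t$ in $L^\infty L^2$ by interpolating between $P_Nv$ and $P_Nv_{tt}=P_N(\Delta v-Vv+G)$. The inequality $\|v\|_{L^\infty(\mathbb R\times\mathbb T)}\le\delta\|v\|_Y+C_\delta\|v\|_{L^\infty L^2}$ then gives (3.6).

*Step 4: in case (a), $u_t=0$.* The difference quotient $v=h^{-1}(u(\cdot+h)-u)$ vanishes in $\mathbb R\times\omega$. It solves $(\Box+V_h)v=0$, with $V_h$ bounded in $Y$ uniformly in $h$. By (3.6), $v$ is bounded in $Z$, so $u_t\in Z$.

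Suppose that $\partial_t^ju\in Z$ for all $j\le n$, where $n\ge1$. With $V=\alpha+f'(u)$, we have
$$(\Box+V)\frac{\partial_t^nu}{n!}=-\sum_{k=2}^n\frac{f^{(k)}(u)}{k!}\sum_{\substack{n_1+\dots+n_k=n\\ n_i\ge1}}\ \prod_{i=1}^k\frac{\partial_t^{n_i}u}{n_i!}. \tag{3.7}$$
Both $V$ and the right side are Lipschitz in $t$ with values in $B^s_{2,\infty}$. Applying (3.6) and (3.5) to difference quotients of $\partial_t^nu$ gives $\partial_t^{n+1}u\in Z$. So all time derivatives of $u$ belong to $Z$.

Let $A_n=\|\partial_t^nu\|_Z/n!$. Since $f$ is analytic and $u$ is bounded, $\|f^{(k)}(u)\|_Y\le C^kk!$. Then (3.5), (3.6) and (3.7) give a constant $C_0$ such that
$$A_n\le C_0A_{n-1}+\sum_{k=2}^nC_0^k\sum_{n_1+\dots+n_k=n}A_{n_1}\cdots A_{n_k},\qquad n\ge2 .$$
By the implicit function theorem, the equation
$$\Phi=A_1\lambda+C_0\lambda\Phi+\frac{C_0^2\Phi^2}{1-C_0\Phi}$$
has a holomorphic solution $\Phi(\lambda)$ near $0$ with $\Phi(0)=0$. By induction, its Taylor coefficients dominate the $A_n$. Hence $u$ is analytic in $t$, with values in $H^1\cap L^\infty$.

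For fixed $t_0$ and small $|r|$, the function $\tilde v(r,x)=u_t(t_0+ir,x)$ solves the elliptic equation
$$(\partial_r^2+\Delta)\tilde v=\big(\alpha+f'(u(t_0+ir))\big)\tilde v .$$
The potential is bounded, and $\tilde v=0$ for $x\in\omega$. An $H^2_{\rm loc}$ solution of $|\Delta_{r,x}\tilde v|\le C|\tilde v|$ on a connected open set vanishes identically if it vanishes on a nonempty open subset [2]. Thus $u_t(t_0)=0$.

*Step 5.* In both cases, $-\Delta u+\alpha u+f(u)=0$. Multiplying by $u$ and using $rf(r)\ge0$ gives $u=0$. $\square$

### 3.2 Bounds for the cost (Proof of Theorem 2.1)

By (2.4), $\|f(u)\|_2\le C_R\|u\|_2$. The equation then gives
$$\|u\|_Q\le C_R\,\mathcal J(z_0)^{1/2}. \tag{3.8}$$
The lower bound in (2.10) follows from (3.8) and (2.3).

For the upper bound, fix $\delta>0$. Call $I_n$ *bad* if $\sup_{I_n}\|u\|_2>\delta$. We claim that there are $T,c>0$, depending only on $R$ and $\delta$, such that
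$$\int_{n-T}^{n+T}\|\sqrt b\,u_t\|_2^2\,dt\ge c\qquad\text{for every bad }I_n\text{ with }n\ge T .$$
Otherwise there are solutions $u_j$ and integers $n_j\ge j$ violating this with $T=j$ and $c=1/j$. The translates $u_j(n_j+\cdot)$ have bounded energy. A subsequence converges in $C_{\rm loc}(\mathbb R;L^q)$ for every $q<\infty$. The limit is nonzero and satisfies the hypotheses of Proposition 2.1, which is impossible.

By the claim and (2.2), the number of bad intervals is at most a constant $n_0(R,\delta)$. On each of them, $\|g(u)\|_2\le C_R\|z_0\|_{\mathcal H}$.

On any other interval, Bernstein's inequality and (2.9) give
$$\|u\|_{L^{2p}(I_n;L^\infty)}\le CN\delta+C_RN^{-2\sigma}\qquad\text{for every dyadic }N.$$
Since $|g(r)|\le C(|r|+|r|^{p-1})|r|$, (2.3) yields
$$\|g(u)\|_{L^2(I_n\times\mathbb T)}\le\epsilon(\delta)\|u\|_{Q(I_n)},$$
where $\epsilon(\delta)\to0$ as $\delta\to0$, for fixed $R$.

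Now apply Lemma 2.1 on $[0,n]$ to the equation $(\Box+m)u=-bu_t-g(u)$. Using (2.2), we get
$$\|u\|_{Q(0,n)}\le C\epsilon(\delta)\|u\|_{Q(0,n)}+C_R\big(1+n_0(R,\delta)^{1/2}\big)\|z_0\|_{\mathcal H}.$$
Choose $\delta$ small and let $n\to\infty$. Then
$$\|u\|_X\le C_R\|z_0\|_{\mathcal H}, \tag{3.9}$$
which, with (2.2), proves the upper bound.

Finally, $\mathcal J(z(t))$ is the tail of a convergent integral. The lower bound therefore gives $z(t)\to0$ in $L^2\times H^{-1}$, and hence weakly in $\mathcal H$. $\square$

### 3.3 Slow decay rate (Proof of Theorem 2.2)

For functions on $[0,\infty)\times\mathbb T$, set
$$\mathcal B(w,\tilde w)^2=\sum_NN\int_0^\infty\|w\|_4^2\,h_N(\tilde w)^2\,dt .$$

**Lemma 3.3.** *We have $\mathcal B(w,\tilde w)\le C\big(\|w\|_Q\|\tilde w\|_E+\|w\|_E\|\tilde w\|_Q\big)$.*

**Proof.** By homogeneity, assume that $\|w\|_E=\|\tilde w\|_E=1$. Let $c_M=\|P_Mw\|_Q$ and $\tilde c_N=\|P_N\tilde w\|_Q$. We first show that
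$$\int_0^\infty h_M(w)^2h_N(\tilde w)^2\,dt\le CM^{1/4}N^{-5/4}(c_M^2+\tilde c_N^2),\qquad M\le N. \tag{3.10}$$

Partition $[0,\infty)$ into intervals $I$ of length $M$, and put
$$a_I=\inf_Ie_M(w),\qquad\gamma_I=\int_I\|P_M\Box w\|_2\,dt,\qquad\tilde\gamma_I=\int_I\|P_N\Box\tilde w\|_2\,dt .$$
By (2.3), $\int_0^\infty e_M(w)^2dt\le CM^2c_M^2$. With the Cauchy–Schwarz inequality, this gives
$$\sum_I\big(a_I^2+\gamma_I^2+\tilde\gamma_I^2\big)\le CM(c_M^2+\tilde c_N^2). \tag{3.11}$$

Split $I$ into at most $1+\tilde\gamma_I$ subintervals, on each of which the integral of $\|P_N\Box\tilde w\|_2$ is at most $1$. Apply (2.7) with $L=M$ on each of them and add the fourth powers. We obtain
$$\|h_N(\tilde w)\|^2_{L^4(I)}\le CM^{1/4}N^{-5/4}(1+\tilde\gamma_I)^{1/2}.$$
Let $x_I=M\|h_M(w)\|^2_{L^4(I)}$. The same subdivision argument, and (2.7) applied directly, give the two bounds
$$x_I\le C(1+\gamma_I)^{1/2},\qquad x_I\le C(a_I+\gamma_I)^2 .$$
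Use the first bound when $\tilde\gamma_I>1$ and the second when $\tilde\gamma_I\le1$. In both cases,
$$x_I(1+\tilde\gamma_I)^{1/2}\le C\big(a_I^2+\gamma_I^2+\tilde\gamma_I^2\big).$$
Hölder's inequality on each $I$ and (3.11) now prove (3.10).

For $M>N$, use (3.10) with the roles of $w$ and $\tilde w$ exchanged. Since $\|w\|_4\le\sum_Mh_M(w)$, we get
$$N^{1/2}\big\|\,\|w\|_4\,h_N(\tilde w)\big\|_{L^2(0,\infty)}\le C\sum_M\min\Big(\frac MN,\frac NM\Big)^{1/8}(c_M+\tilde c_N).$$
The $\ell^2$ norm in $N$ of the right side is at most $C(\|w\|_Q+\|\tilde w\|_Q)$. $\square$

**Lemma 3.4.** *Assume (H2) and (H3). Let $u,\tilde u,\phi\in X$ with $\|u\|_E,\|\tilde u\|_E\le R$. Then*
$$\int_0^\infty|\langle g(u),\phi_t\rangle|\,dt\le C_R\|u\|_Q\|u\|_X^2\|\phi\|_X, \tag{3.12}$$
$$\int_0^\infty|\langle g(u)-g(\tilde u),\phi_t\rangle|\,dt\le C_R\big(\|u\|_X+\|\tilde u\|_X\big)^2\|u-\tilde u\|_X\|\phi\|_X. \tag{3.13}$$

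**Proof.** Put $v=u-\tilde u$ and $U=\|u\|_4+\|\tilde u\|_4$. Write $G=g(u)-g(\tilde u)=\mu v$, where $\mu=\int_0^1g'(\tilde u+\lambda v)\,d\lambda$. By (H2) and (H3),
$$|g'(r)|\le C(r^2+|r|^{p-1}),\qquad|g''(r)|\le C(|r|+|r|^{p-2}).$$
Hence (2.4) with $q=4$ gives
$$\|\mu\|_2\le C_RU^2,\qquad\|\delta_y\mu\|_2\le C_RU\big(\|\delta_yu\|_4+\|\delta_y\tilde u\|_4\big).$$
For any $w$, we have $\|\delta_yw\|_4\le C\sum_N\min(1,N|y|)h_N(w)$. Therefore
$$\|\delta_yG\|_{4/3}\le C_RU\sum_N\min(1,N|y|)H_N,\qquad H_N=Uh_N(v)+\|v\|_4\big(h_N(u)+h_N(\tilde u)\big).$$

Let $\tilde P_M$ be a slightly wider Littlewood–Paley multiplier with $\tilde P_MP_M=P_M$. For $M\ge2$, its kernel has integral zero, so
$$\|\tilde P_MG\|_{4/3}\le C_RU\sum_N\min(1,N/M)H_N .$$
This also holds for $M=1$, because $\|G\|_{4/3}\le C_RU^2\|v\|_4$. Since $\|P_M\phi_t\|_4\le Mh_M(\phi)$, it follows that
$$\int_0^\infty|\langle G,\phi_t\rangle|\,dt\le C_R\sum_{M,N}\frac{\min(M,N)}{\sqrt{MN}}\big(N^{1/2}\|H_N\|_{L^2_t}\big)\big(M^{1/2}\|Uh_M(\phi)\|_{L^2_t}\big).$$
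The matrix $\min(M,N)/\sqrt{MN}$ is bounded on $\ell^2$ by Schur's test. Lemma 3.3 now gives (3.13). When $\tilde u=0$, the bound is $C_R\mathcal B(u,u)\mathcal B(u,\phi)$, which gives (3.12). $\square$

**Proof of Theorem 2.2.** *Part (1).* Fix $T>0$ and $\Phi\in\mathcal H$. Define $\phi$ by $(\phi,\phi_t)(T)=\Phi$ and
$$(\Box+m)\phi=b\phi_t\quad\text{on }[0,T],\qquad(\Box+m)\phi=-b\phi_t\quad\text{on }[T,\infty).$$
Thus $\phi$ is damped in both time directions away from $T$. The energy identity and Lemma 2.1 give $\|\phi\|_X\le C\|\Phi\|_{\mathcal H}$, with $C$ independent of $T$. By duality,
$$\langle z(T)-S(T)z_0,\Phi\rangle_{\mathcal H}=-\int_0^T\langle g(u),\phi_t\rangle\,dt .$$
Estimate (2.11) follows from (3.12), (3.8) and (3.9).

Apply (2.11) with initial state $z(t_0)$. Since $S(t)z(t_0)\to0$ as $t\to\infty$, we get
$$\limsup_{t\to\infty}\|z(t)\|_{\mathcal H}\le C_R\,\mathcal J(z(t_0))^{1/2}.$$
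By Theorem 2.1, the right side tends to $0$ as $t_0\to\infty$.

*Part (2).* The ball $\|z_0\|_{\mathcal H_1}\le R$ is compact in $\mathcal H$. The energy $E(t)$ is continuous in $z_0$ and decreases to $0$. By Dini's theorem, the convergence is uniform on this ball. By (3.9), for any $\delta\in(0,1]$ there is an integer $t_0=t_0(R,\delta)$ such that $\|u\|_{X(J)}\le\delta$ on $J=[t_0,\infty)$.

For $h>0$, let $v=u(\cdot+h)-u$ and $G=g(u(\cdot+h))-g(u)$. Then $v\in X$ and $(\Box+m)v+bv_t=-G$. The energy identity and (3.13) give
$$\|v\|_{E(J)}^2+\|\sqrt b\,v_t\|^2_{L^2(J\times\mathbb T)}\le C\|(v,v_t)(t_0)\|_{\mathcal H}^2+C\delta^2\|v\|_{X(J)}^2 .$$
By (2.9) and (2.3), $\|G\|_{L^2(J\times\mathbb T)}\le C\delta\|v\|_{Q(J)}$. These constants do not depend on $R$. For a small fixed $\delta$, Lemma 2.1 therefore yields
$$\|v\|_{X(J)}\le C\|(v,v_t)(t_0)\|_{\mathcal H}.$$

On $[0,t_0]$, Gronwall's inequality and Duhamel's formula give
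$$\|(v,v_t)(t)\|_{\mathcal H}\le C_R\|z(h)-z_0\|_{\mathcal H}\le C_Rh\|z_0\|_{\mathcal H_1}.$$
Divide by $h$ and let $h\to0$. We obtain
$$\|z_t\|_{L^\infty(0,\infty;\mathcal H)}+\|u_t\|_{L^2((0,\infty)\times\mathbb T)}\le C_R\|z_0\|_{\mathcal H_1}.$$
The first term and the equation bound $\Delta u$ in $L^2$, which proves the $\mathcal H_1$ bound in (2.12).

Next, multiply (2.1) by $u$ and use $rf(r)\ge0$:
$$\int_0^T\big(\|\nabla u\|_2^2+\alpha\|u\|_2^2\big)dt\le\int_0^T\|u_t\|_2^2\,dt+C_R\|z_0\|_{\mathcal H}^2 .$$
Hence $\int_0^\infty E\,dt\le C_R\|z_0\|^2_{\mathcal H_1}$. Since $E$ is nonincreasing, $(1+t)E(t)\le E(0)+\int_0^tE$. This completes the proof of (2.12).

*Part (3).* Assume (2.13). Suppose that (2.14) holds with some exponent $\gamma\ge\frac12$ in place of $\beta$; by (2.12), it does for $\gamma=\frac12$. We have $\|u\|_\infty\le C\|u\|_{H^1}^{3/4}\|u\|_{H^2}^{1/4}$. By (H3) and the $\mathcal H_1$ bound,
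$$\|(0,g(u))\|_{\mathcal H_1}\le C_R\|u\|_\infty^2\|u\|_{H^1}\le C_R(1+t)^{-5\gamma/2}\|z_0\|_{\mathcal H_1}.$$
Since $5\gamma/2>1$, Duhamel's formula and (2.13) give (2.14) with exponent $\min(\beta,5\gamma/2)$. Finitely many repetitions reach $\beta$.

Conversely, apply (2.14) to the data $\epsilon z_0$, divide by $\epsilon$, and let $\epsilon\to0$ at fixed $t$. The nonlinear term is $O(\epsilon^2)$ in $L^2$, so the limit is (2.13). $\square$

## 4 Examples

### 4.1 A square damped on a strip

Let $\Omega=(0,1)^2$, $0<d<1$ and $p\ge3$. Consider
$$u_{tt}-\Delta u+\mathbf 1_{\{x_1<d\}}u_t+|u|^{p-1}u=0,\qquad u|_{\partial\Omega}=0 .$$
Hypotheses (H1), (H2)(b) and (H3) hold, and Remark 2.2 applies. So the energy of every finite-energy solution tends to zero.

Stahn [19] proved that the optimal exponent in (2.13) is $\beta=2/3$. By Theorem 2.2(3), data of norm at most $R$ in $(H^2\cap H_0^1)\times H_0^1$ satisfy
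$$E(t)\le C_R(1+t)^{-4/3}\|z_0\|^2_{H^2\times H^1}.$$
The exponent $4/3$ cannot be improved in this estimate.

### 4.2 Damping on a small disc

Consider $u_{tt}-\Delta u+u+b(x)u_t+u^3=0$ on $\mathbb T$, where $b$ is the indicator function of an arbitrarily small disc. Hypotheses (H1), (H2)(a) and (H3) hold. Every finite-energy solution tends to zero, and $E(t)=O(1/t)$ for data in $H^2\times H^1$.

A smoother damping gives a better rate. Take the Dirichlet problem for $u_{tt}-\Delta u+bu_t+u^3=0$ on $(0,\pi)^2$. Let $b=\exp(-1/(r^2-|x-x_0|^2))$ on a disc $|x-x_0|<r$ compactly contained in the square, and $b=0$ elsewhere. By [1, Theorems 2.5 and 2.6, Remark 2.7], (2.13) holds for every $\beta<1$ and fails for $\beta>1$. By Theorem 2.2(3), the same is true of (2.14).

## 5 Conclusions

We studied defocusing semilinear waves on flat two-dimensional tori and rectangles, without any control condition on the rays, and obtained two results.

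1. The infinite-horizon quadratic cost is bounded above by the energy and below by the squared $L^2\times H^{-1}$ norm. This holds for any open damping region when $f$ is analytic, and for $C^2$ nonlinearities when the region contains a strip.

2. If $f$ has no quadratic term, the energy of every solution tends to zero, and smooth solutions have the same polynomial decay exponents as linear ones. Thus, in this geometry, the integrability of the linear rate assumed in [16] is not needed.

Several cases are not covered. Without (H3) we prove only weak convergence. The estimate of Lemma 3.4 has no spare power of the frequency, so quadratic terms need a new argument. We do not know whether analyticity can be dropped when $\omega$ contains no closed geodesic. Finally, the counting argument and the directional weights use the flat two-dimensional geometry, so higher dimensions and general surfaces with slow linear decay are not treated here.
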